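\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\disc}{disc}
\newcommand{\p}{\mathfrak p}
\newcommand{\PP}{\mathfrak P}

\begin{document}

\title{Branching and post-critically infinite quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a quadratic polynomial over $\mathbb Q$ with infinite critical orbit, and let $G$ be the Galois group of the tree of iterated pre-images of a point that is neither periodic nor post-critical. Jones conjectured that $G$ has finite index in the automorphism group of the tree. Outside special families, the known approaches need the $abc$ conjecture or Vojta's conjecture. We prove a local form of the conjecture unconditionally. For every $J$ and all but finitely many vertices $v$, each element of the commutator subgroup of the automorphism group of the $J$ levels above $v$ is induced by an element of $G$ that fixes every vertex of the infinite tree not lying above $v$. In particular, $G$ is a weakly branch group whenever the iterates are irreducible. We deduce that the Jones--Boston types of vertices with distinct grandparents on a high level are independent up to finite index. When the iterates are irreducible, we also deduce that every proper Galois subfield of the tower is abelian over a finitely ramified field. All of this holds over any number field for eventually stable base points.
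\end{abstract}

\subjclass[2010]{Primary 11R32, 20E08, 37P15}
\keywords{arboreal Galois representation, weakly branch group, rigid stabilizer, Markov process}
\maketitle

\section{Introduction}

Let $K$ be a number field and $\alpha\in K$. Every quadratic polynomial over $K$ is conjugate over $K$ to one of the form $f(x)=x^2+c$, and we work with this form. Write $f^n$ for the $n$th iterate and $c_k=f^k(0)$. If $\alpha\neq c_k$ for all $k\ge1$, the sets $f^{-n}(\alpha)$ are the levels of a complete binary rooted tree $T$, the \textbf{pre-image tree}. Its vertices generate a Galois extension $K_\infty$ of $K$, and
$$G=\Gal(K_\infty/K)\le \Aut(T).$$

When $f$ is post-critically finite (PCF), there are explicit groups with which $G$ can be compared. These are the iterated monodromy groups computed by Pink \cite{Pink}, and the Markov groups that Goksel \cite{Goksel} built from the Markov process of Jones and Boston \cite{Settled}. The Markov process lets different factors of an iterate evolve independently. In the Markov groups this independence takes the form of \emph{branching}: they contain large subgroups that act on one subtree and fix everything else.

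Suppose instead that $f$ is not PCF and $\alpha$ is not periodic. Then Jones's conjecture (\cite{survey}, Conjecture 3.11) predicts that $G$ has finite index in $\Aut(T)$, which is the strongest possible kind of branching. For irreducible iterates this is known under the $abc$ conjecture, see \cite{GNT} and \cite{survey}. The unconditional results concern special base points. The main ones are preperiodic $\alpha$ (\cite{Jones08}), and $\alpha=0$ with $c$ in suitable congruence classes (\cite{Odoni}, \cite{Stoll92}, \cite{Stoll26}). For general $\alpha$, Ferraguti and Pagano \cite{FP} showed that $G$ is not topologically finitely generated.

In this paper we show that $G$ branches, with no Diophantine conjecture and no special choice of $\alpha$. We say that $(f,\alpha)$ is \textbf{eventually stable} if the number of irreducible factors of $f^n-\alpha$ over $K$ is bounded. In the three theorems below, $f$ is not PCF, $\alpha$ is neither periodic nor post-critical, and $(f,\alpha)$ is eventually stable. \textbf{The last condition is automatic when $\boldsymbol{c\in\mathbb Q}$}, as we verify in Section 7.

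\begin{theorem}\label{t1}
Let $J\ge1$. The following holds for all but finitely many vertices $v$. Every automorphism of the $J$ levels above $v$ that is an even permutation on each of these levels is induced by an element of $G$ that fixes every vertex of $T$ not lying above $v$. In particular, if every $f^n-\alpha$ is irreducible, then $G$ is a weakly branch group.
\end{theorem}

Jones's conjecture for $(f,\alpha)$ is equivalent to the same statement without the parity condition. We do not remove that condition, so we do not prove the conjecture. However, the elements we construct are controlled on all levels of the tree at once, and this gives two of the conjecture's consequences in a weaker form.

\begin{theorem}\label{t2}
Let $X$ be a set of vertices on a sufficiently high level, no two of which have the same grandparent. Then the types of the vertices in $X$, which are infinite strings of signs, are independent up to finite index.
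\end{theorem}

\begin{theorem}\label{t3}
Suppose every $f^n-\alpha$ is irreducible. Then every Galois extension of $K$ properly contained in $K_\infty$ is an abelian extension of a field in which only finitely many primes of $K$ ramify.
\end{theorem}

The usual route to results of this kind is to find, for each large $n$, a prime that divides $c_n-\alpha$ to an odd power and divides no earlier term. That step is the one that needs $abc$. We allow the prime to divide any number of earlier and later terms. Its inertia group then acts on many parts of the tree, but near any given vertex it acts along at most two paths. We conjugate two inertia elements until their supports meet only above $v$, and take their commutator.

Several ingredients have a history. Obtaining transpositions from odd valuations, and reducing surjectivity to independence modulo squares, go back to Odoni \cite{Odoni} and Stoll \cite{Stoll92}. Finiteness theorems for points on curves were used to produce odd valuations in \cite{Jones08} and \cite{FP}. The fact that a prime dividing two terms makes $\alpha$ periodic modulo that prime appears in \cite{Jones08} and \cite{GNT}. Commutators of elements with nearly disjoint supports are a standard device in the theory of branch groups \cite{Grig}.

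The paper is organized as follows. Section 2 fixes notation and formulates the problem, and Section 3 collects facts about groups acting on trees. Section 4 studies a single inertia group. Theorem \ref{t1} is proved in Section 5, and precise versions of Theorems \ref{t2} and \ref{t3} in Section 6. Section 7 treats eventual stability. Section 8 describes what remains open.

\section{The pre-image tree and the main problem}

\textbf{Throughout, the $\boldsymbol{c_k}$ are pairwise distinct, $\boldsymbol{\alpha}$ is not periodic, and $\boldsymbol{\alpha\ne c_k}$ for all $\boldsymbol{k\ge1}$.} Then $c_k\neq0$ for $k\geq 1$, and the sets $V_n=f^{-n}(\alpha)$ are disjoint. We call $V_n$ the $n$th \textbf{level}. The children of a vertex $v$ are $\pm\sqrt{v-c}$, so the sibling of a vertex $w$ is $-w$.

Let $T_v$ be the subtree formed by $v$ and the vertices above it. The vertices in $f^{-d}(v)$ have \textbf{depth} $d$ in $T_v$. An \textbf{end} is an infinite upward path $a=(a(0),a(1),\dots)$ starting at $\alpha$. The ends form a compact space $\partial T$. It has an $\Aut(T)$-invariant probability measure $\mu$, and the set $\partial T_v$ of ends through $v\in V_n$ has measure $2^{-n}$.

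For $g\in\Aut(T)$, let $\Supp(g)$ be the set of vertices moved by $g$. We say that $g$ \textbf{flips at} $u$ if it fixes $u$ and exchanges the children of $u$. If $g$ fixes $z$, then every vertex of $\Supp(g)\cap T_z$ lies above a vertex of $T_z$ at which $g$ flips.

Let $W_J$ be the automorphism group of the binary tree of height $J$, and let $W_J'$ be its commutator subgroup. The stabilizer $G_v=\Gal(K_\infty/K(v))$ acts on the vertices of depth at most $J$ in $T_v$, which gives a homomorphism
$$\rho_{v,J}:G_v\to W_J.$$

\begin{definition}
The \textbf{rigid stabilizer} of $v$ is
$$R(v)=\{g\in G \mid \Supp(g)\subseteq T_v\}.$$
It is a closed normal subgroup of $G_v$. The group $G$ is \textbf{weakly branch} if it is transitive on each level and $R(v)\neq1$ for all $v$.
\end{definition}

If $G$ has finite index, then $R(v)=\Aut(T_v)$ for all but finitely many $v$. Conversely, suppose $\rho_{v,1}(R(v))=W_1$ for all but finitely many $v$. Then for large $n$ the group $G$ induces every automorphism of the first $n+1$ levels that is trivial on $V_n$, so $G$ has finite index. Hence Jones's conjecture is an answer to the following question.

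\begin{question}
How large is $\rho_{v,J}(R(v))$ when $v$ lies on a high level?
\end{question}

\textbf{In Sections 4, 5 and 6 we assume that $\boldsymbol{(f,\alpha)}$ is eventually stable.} The number of $G$-orbits on $V_n$ is nondecreasing, so it is constant from some level $n_0$ on. Thus $G_v$ is transitive on each depth of $T_v$ whenever $v$ has level at least $n_0$. In particular, $G$ has finitely many orbits on $\partial T$, and each is a union of sets $\partial T_v$ with $v\in V_{n_0}$.

\section{Preliminaries from group theory}

Let $\sgn_k:W_J\to\{\pm1\}$ be the sign of the permutation of the vertices of depth $k$. It is well known that $(\sgn_1,\dots,\sgn_J)$ identifies $W_J/W_J'$ with $\{\pm1\}^J$. It follows that the orbits of $W_J'$ on depth $J$ are the two halves, each of size $2^{J-1}$. We write $[g,h]=ghg^{-1}h^{-1}$.

\begin{lemma}\label{gen}
For $k=1,\dots,J$, let $t_k\in W_J$ act trivially on depth $k-1$ and as a transposition on depth $k$. Then $t_1,\dots,t_J$ generate $W_J$.
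\end{lemma}
\begin{proof}
By induction they generate a group that maps onto $W_{J-1}$. The conjugates of $t_J$ under this group generate the kernel of $W_J\to W_{J-1}$.
\end{proof}

\begin{lemma}\label{comm}
If $g,h\in G_v$ and $\Supp(g)\cap\Supp(h)\subseteq T_v$, then $[g,h]\in R(v)$.
\end{lemma}
\begin{proof}
Both elements preserve the complement of $T_v$, and there they have disjoint supports.
\end{proof}

\begin{lemma}\label{small}
\begin{itemize}
\item[(i)] If $X$ is a set of at most two vertices of depth $2$, then $gX\cap X=\emptyset$ for some $g\in W_2$.
\item[(ii)] If $y\in W_3$ flips at the root, then some conjugate of $y$ does not commute with $y$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) If $X$ lies in one half of the tree, exchange the halves. Otherwise flip at both vertices of depth $1$.

(ii) If not, the normal closure of $y$ is abelian. Let $t\in W_2$ act on the left half. Then $[t,y]$ lies in the normal closure, preserves the left half, and acts on it as $t$. But $W_2$ is not abelian.
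\end{proof}

\begin{lemma}\label{displace}
Let $H\le\Aut(T)$ be a closed subgroup with no finite orbit on $\partial T$. There is an $N$ such that for all $X,Y\subseteq V_N$ of size at most $2$, some $h\in H$ satisfies $hX\cap Y=\emptyset$.
\end{lemma}
\begin{proof}
The open sets $\{a\in\partial T\mid |H\cdot a(n)|\ge5\}$ increase with $n$ and cover $\partial T$. So for some $N$, all orbits of $H$ on $V_N$ have at least five elements. For Haar-random $h\in H$, each of the at most four events $hx=y$, with $x\in X$ and $y\in Y$, has probability at most $1/5$.
\end{proof}

\section{Warm-up: one inertia group}

\begin{definition}
Let $N\ge1$. A prime $\p$ of $K$ is \textbf{$\boldsymbol N$-good} if it is odd, $c$ and $\alpha$ are $\p$-integral, and $\p$ divides none of the numbers
$$c_i,\qquad c_i-\alpha,\qquad f^i(\alpha)-\alpha\qquad(1\le i\le N+1).$$
An element of $G$ is an \textbf{$\boldsymbol N$-inertia element} if it lies in the inertia group of a prime $\PP$ of $K_\infty$ above an $N$-good prime.
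\end{definition}

The listed numbers are nonzero, so all but finitely many primes are $N$-good. Fix such a $\p$ and a prime $\PP$ above it. All vertices are $\PP$-integral, and congruences below are modulo $\PP$. Call a vertex \textbf{critical} if it is congruent to $c$, and \textbf{marked} if it is congruent to $c_k$ for some $k\ge1$. Critical vertices are marked, and the parent of a marked vertex is marked.

An element of the inertia group preserves residues. If it flips at $u$, the children $\pm w$ of $u$ are congruent, so $w\equiv0$ and $u\equiv c$. Thus
\begin{equation}\label{flip}
\text{an inertia element flips only at critical vertices.}
\end{equation}

\begin{lemma}\label{marked}
Let $\p$ be $N$-good, and let $z$ be any vertex.
\begin{itemize}
\item[(i)] $T_z$ has at most one critical vertex of depth at most $N$. If $z=\alpha$, it has none.
\item[(ii)] For each $d\le N$, $T_z$ has at most two marked vertices of depth $d$.
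\item[(iii)] Suppose $V_N$ has two marked vertices. Then the levels of any two distinct critical vertices of $T$ differ by more than $N$, and only finitely many ends consist entirely of marked vertices.
\end{itemize}
\end{lemma}
\begin{proof}
We use two observations.
\begin{itemize}
\item[(a)] If vertices on levels $n<n'$ are congruent, then applying $f^{n'}$ gives $f^{n'-n}(\alpha)\equiv\alpha$. Hence $n'-n>N$.
\item[(b)] If distinct vertices on the same level are congruent, then so are the two children of their highest common ancestor. These children are therefore congruent to $0$.
\end{itemize}

(i) Suppose $x\ne x'$ are two such vertices. By (a) they lie on the same level. By (b), $c_{s+1}\equiv f^s(x)\equiv0$ for some $0\le s<N$, which is excluded. A critical vertex of level $n\le N$ would give $\alpha\equiv c_{n+1}$, which is also excluded.

(ii) Call a vertex a fork if both of its children are marked. It is enough to show that $T_z$ has at most one fork of depth less than $N$. Let $P$ be the set of residues of the $c_k$, $k\ge 1$.

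If $0\in P$, then $f$ permutes $P$. So the children of a fork are congruent, every fork is critical, and (i) applies.

If $0\notin P$, then by (b) the marked vertices on any one level have distinct residues. The residue of a fork therefore has two pre-images in $P$. Since $P$ is the forward orbit of one point, at most one residue has this property. So any two forks are congruent. They cannot lie on the same level, and by (a) their levels differ by more than $N$.

(iii) There is a fork of level less than $N$, and it is not critical by (i). Hence $0\notin P$. Now each level has at most one critical vertex and at most $|P|$ marked vertices, and (a) finishes the proof.
\end{proof}

Combining \eqref{flip} with parts (i) and (ii) for $z=\alpha$, we get the following.

\begin{corollary}\label{two}
An $N$-inertia element acts trivially on $V_N$, and its support lies in $T_s\cup T_{s'}$ for some $s,s'\in V_N$, possibly equal. \qed
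\end{corollary}

The next proposition contains the only deep Diophantine input of the paper. This is Faltings's theorem \cite{Faltings}: a curve of genus at least $2$ over a number field has finitely many rational points.

\begin{proposition}\label{window}
For each $N$ there is an $m(N)\ge n_0$ such that the following hold for every vertex $v$ of level at least $m(N)$.
\begin{itemize}
\item[(i)] For each $k=1,\dots,N$, there is an $N$-inertia element $y_k\in G_v$ that acts trivially on depth $k-1$ of $T_v$ and as a transposition on depth $k$.
\item[(ii)] $\rho_{v,N}$ is surjective.
\item[(iii)] $c_1-v,\dots,c_N-v$ are independent in $K(v)^\times/K(v)^{\times2}$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $v_0\in V_{n_0}$, and let $v\in T_{v_0}$ have depth $d\ge3$. Since $f^d-v_0$ is irreducible over $K(v_0)$, the norm of $c_k-v$ from $K(v)$ to $K(v_0)$ is $c_{k+d}-v_0$. Suppose $c_k-v$ has even valuation at every prime of $K(v)$ above an $N$-good prime. Then so does its norm. The norm therefore lies in one of finitely many square classes $\delta$ of $K(v_0)$, depending only on $N$ and $v_0$. Thus $c_{k+d-3}$ is the $x$-coordinate of a $K(v_0)$-point on
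$$\delta y^2=f^3(x)-v_0 .$$
The right side is separable of degree $8$, so this curve has genus $3$. As the $c_j$ are distinct, $k+d$ is bounded. Hence we can choose $m(N)$ so that, for every $v$ of level at least $m(N)$ and every $k\ge 1$, the element $c_k-v$ has odd valuation at some prime of $K(v)$ above an $N$-good prime.

Fix $k\le N$, and extend such a prime to a prime $\PP$ of $K_\infty$. We have
\begin{equation}\label{prod}
c_k-v=\prod_{u\in f^{-(k-1)}(v)}(c-u).
\end{equation}
So some vertex $u_0$ of depth $k-1$ is critical. By Lemma \ref{marked}(i), it is the only critical vertex of depth at most $N$ in $T_v$. By \eqref{prod}, $c_j-v$ is then a unit at $\PP$ for all $j\le N$ with $j\ne k$. This proves (iii).

Choose one child of each $u$ in \eqref{prod}, and let $t\in K_\infty$ be the product of these children. Then $t^2=\pm(c_k-v)$, so $K(v,t)/K(v)$ is ramified at $\PP$. Take $y_k\in G_v$ in the inertia group of $\PP$ with $y_k(t)=-t$. It acts nontrivially on depth $k$, and by \eqref{flip} the only vertex of depth less than $k$ at which it can flip is $u_0$. This proves (i), and (ii) follows from Lemma \ref{gen}.
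\end{proof}

Proposition \ref{window} says nothing about the action of $y_k$ outside $T_v$. That action is in general nontrivial, and may begin on levels far below $v$. The next section removes it.

\section{Rigid stabilizers}

\begin{maintheorem}\label{A}
For each $J\ge1$, we have $\rho_{v,J}(R(v))\supseteq W_J'$ for all but finitely many vertices $v$.
\end{maintheorem}

This is Theorem \ref{t1}. Since $R(v')\subseteq R(v)$ for $v'\in T_v$, it implies that $R(v)\ne1$ for every $v$.

Replacing $K$ by a finite extension preserves eventual stability and replaces $G$ by a subgroup. So \textbf{in the proof of Theorem \ref{A} we assume $\boldsymbol{\sqrt{-1}\in K}$}. Call a vertex $z$ a \textbf{seed} if $\rho_{z,3}(R(z))\ne1$. We first show that one seed on a high level yields the theorem above it, and then we construct seeds.

If $b_0,b_1,\dots,b_d$ is an upward path, we call $T_{-b_1},\dots,T_{-b_d}$ its \textbf{side trees}. The tree $T_{b_0}$ is the disjoint union of the side trees, $T_{b_d}$, and $\{b_0,\dots,b_{d-1}\}$. An element fixing $b_d$ fixes the path and preserves each side tree.

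\subsection{Propagation}

\begin{proposition}\label{propagate}
Let $J\ge3$ and $N=J+23$. Let $z$ be a seed of level at least $m(N)$. Then $\rho_{v,J}(R(v))\supseteq W_J'$ for every $v\in T_z$ of depth at least $10$.
\end{proposition}
\begin{proof}
A vertex satisfying the conclusion is again a seed, and every integer $d\ge10$ is a sum of integers between $10$ and $19$. So we may assume that $v$ has depth $d$ with $10\le d\le19$. Side trees will refer to the path from $z$ to $v$.

Some element of $R(z)$ moves a vertex of depth $3$. Conjugating by $G_z$, we get an $r\in R(z)$ that moves the ancestor of $v$ of depth $3$. Let $y_1,\dots,y_J\in G_v$ be the $N$-inertia elements of Proposition \ref{window}(i).

The element $y_k$ flips at a vertex of $T_v$ whose depth in $T_z$ is $d+k-1\le N$. By \eqref{flip} and Lemma \ref{marked}(i), it has no other flip of depth at most $N$ in $T_z$. Each of its remaining flips in $T_z$ lies above a marked vertex of depth $N$. So Lemma \ref{marked}(ii) gives vertices $s_k,s_k'$ of depth $N$ in $T_z$ such that
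$$\Supp(y_k)\cap T_z\subseteq T_v\cup T_{s_k}\cup T_{s_k'}.$$
Put
$$x_k=[y_k,r]=y_k\cdot(ry_k^{-1}r^{-1}).$$
This lies in $R(z)$, because $R(z)$ is normal in $G_z$. Inside $T_z$, the second factor is supported in $T_{rv}\cup T_{rs_k}\cup T_{rs_k'}$. Since $d+J<N$, the element $x_k$ fixes $v$, and
$$\rho_{v,J}(x_k)=\rho_{v,J}(y_k).$$
Let $S_k$ be the set of those vertices among $rv,s_k,s_k',rs_k,rs_k'$ that are not in $T_v$. Then
$$\Supp(x_k)\subseteq T_v\cup\bigcup_{t\in S_k}T_t.$$
Each $t\in S_k$ lies in a side tree and has depth at least $7$ in that side tree. Indeed, this depth is at least $d-3$ for $t=rv$, and at least $N-19$ for the others.

Fix $k,l\le J$. Identify $W_N$ with the automorphism group of $T_z$ up to depth $N$, and choose $\bar g$ uniformly at random among the elements that are trivial on $T_v$. These elements act transitively on depth $7$ of each side tree. Let $t\in S_k$ and $t'\in S_l$. The trees $T_t$ and $T_{\bar gt'}$ can meet only if $t$ and $\bar gt'$ lie in the same side tree and have the same ancestor of depth $7$ in it. This has probability at most $2^{-7}$. There are at most $25$ pairs $(t,t')$ and $25<2^7$, so some $\bar g$ separates all of them. By Proposition \ref{window}(ii), $\bar g$ lifts to some $g\in G_z$.

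Now the supports of $x_k$ and $gx_lg^{-1}$ meet only inside $T_v$. By Lemma \ref{comm}, their commutator lies in $R(v)$. As $\rho_{v,J}(g)=1$, its image in $W_J$ is $[\rho_{v,J}(y_k),\rho_{v,J}(y_l)]$. So $\rho_{v,J}(R(v))$ is a normal subgroup of $W_J$ that contains the pairwise commutators of a generating set (Lemma \ref{gen}). It therefore contains $W_J'$.
\end{proof}

\subsection{Constructing a seed}

To start the propagation, we need to move supports in all the side trees of a path at the same time, however long the path is.

\begin{lemma}\label{path}
Let $b_0,\dots,b_d$ be an upward path with $b_0$ of level at least $m(4)$. Then the homomorphism
$$(\rho_{b_d,3},\rho_{-b_1,2},\dots,\rho_{-b_d,2}):G_{b_d}\to W_3\times W_2^{\,d}$$
is surjective.
\end{lemma}
\begin{proof}
The target is a finite $2$-group, so it suffices to show that no nontrivial quadratic character of it is trivial on the image. For any vertex $v$ we have
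$$\disc(f^k-v)=\pm4^{2^{k-1}}\disc(f^{k-1}-v)^2\,(c_k-v).$$
Since $\sqrt{-1}\in K$, the sign on depth $k$ of $T_v$ is the quadratic character attached to $c_k-v$. So we must show that no nonempty product of distinct members of the list
\begin{equation}\label{list}
c_k-b_d\quad(1\le k\le3),\qquad c_k+b_i\quad(1\le k\le2,\ 1\le i\le d)
\end{equation}
is a square in $K(b_d)$.

We use induction on $d$. For $d=0$ this is Proposition \ref{window}(iii). Let $d\ge1$, and suppose that such a product
$$q=q'\prod_{k\in I}(c_k-b_d)\prod_{k\in E}(c_k+b_d)$$
is a square. Here $I\subseteq\{1,2,3\}$ and $E\subseteq\{1,2\}$, and $q'\in K(b_{d-1})$ collects the factors with $i<d$. The extension $K(b_d)=K(b_{d-1})(\sqrt{c_1-b_{d-1}})$ is quadratic, and $c_k\pm b_d$ has norm $c_{k+1}-b_{d-1}$. Taking the norm of $q$ and applying Proposition \ref{window}(iii) to $b_{d-1}$, we find that $I=E$. Hence
$$q=q'\prod_{k\in E}(c_{k+1}-b_{d-1})\in K(b_{d-1}).$$
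Therefore $q$ or $q\,(c_1-b_{d-1})$ is a square in $K(b_{d-1})$. Both are nonempty products of distinct members of the list \eqref{list} for the path $b_0,\dots,b_{d-1}$. This contradicts the induction hypothesis.
\end{proof}

\begin{lemma}\label{seed}
Let $b_0$ have level at least $m(4)$. Let $y$ be a $4$-inertia element that fixes $b_0$ and is nontrivial on $T_{b_0}$. Assume one of the following.
\begin{itemize}
\item[(i)] $\Supp(y)\subseteq T_{b_0}$.
\item[(ii)] $\Supp(y)\subseteq T_{b_0}\cup T_s$ for a vertex $s\neq b_0$ on the same level as $b_0$, and some $h\in G$ is trivial on $T_{b_0}$ and moves $s$.
\end{itemize}
Then $T_{b_0}$ contains a seed.
\end{lemma}
\begin{proof}
Let $u$ be a vertex of least depth in $T_{b_0}$ at which $y$ flips, and let $b_0,\dots,b_d=u$ be the path to it.

We claim that $y$ acts trivially on depth $2$ of each side tree $T_{-b_i}$. Otherwise it flips at a vertex $u'$ of depth at most $1$ in $T_{-b_i}$. By the choice of $u$ we have $d\le i+1$. Then $u$ and $u'$ are distinct critical vertices of depth at most $2$ in $T_{b_{i-1}}$, contrary to Lemma \ref{marked}(i).

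Let $X_i$ be the set of marked vertices of depth $2$ in $T_{-b_i}$. It has at most two elements by Lemma \ref{marked}(ii). By the claim and \eqref{flip}, the support of $y$ in $T_{-b_i}$ lies above $X_i$. Lemmas \ref{small} and \ref{path} give a $g\in G_u$ such that $gX_i\cap X_i=\emptyset$ for all $i$, and such that $\rho_{u,3}(gyg^{-1})$ does not commute with $\rho_{u,3}(y)$.

In case (ii) we can also arrange that $gs\ne s$. Indeed, if $gs=s$, replace $g$ by $hg$, which has the same action on $T_{b_0}$.

The supports of $y$ and $gyg^{-1}$ now meet only inside $T_u$. By Lemma \ref{comm}, $[y,gyg^{-1}]\in R(u)$, and this element has nontrivial image in $W_3$. So $u$ is a seed.
\end{proof}

\subsection{Proof of Theorem A}

Call an orbit $\Omega$ of $G$ on $\partial T$ \textbf{seeded} if there are seeds $z$ of arbitrarily high level with $\partial T_z\subseteq\Omega$. By Proposition \ref{propagate} and conjugation, the conclusion of Theorem \ref{A} then holds for all but finitely many of the vertices lying on ends in $\Omega$. (The cases $J<3$ follow from $J=3$.) There are finitely many orbits, so it remains to show that each orbit $\Omega$ is seeded. We say that $h\in G$ is trivial near an end $a$ if it is trivial on $T_{a(m)}$ for some $m$.

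Fix $v\in V_{n_0}$ with $\partial T_v\subseteq\Omega$. For each $N\ge\max(n_0,4)$, apply Proposition \ref{window}(i) to a high vertex of $T_v$. This gives an $N$-inertia element $y_N$ that is nontrivial on $T_v$. By Corollary \ref{two}, there are $s_N,s_N'\in V_N$, possibly equal, with $s_N\in T_v$, such that $y_N$ is supported in $T_{s_N}\cup T_{s_N'}$ and is nontrivial on both of these trees. Pass to a subsequence along which $s_N$ and $s_N'$ converge to ends $a\in\Omega$ and $a'$. Then for each $m$, and all large $N$ in the subsequence,
\begin{equation}\label{shrink}
y_N\text{ fixes }V_m,\text{ is supported in }T_{a(m)}\cup T_{a'(m)},\text{ and is nontrivial on both trees.}
\end{equation}

If $a=a'$, then $\Omega$ is seeded by Lemma \ref{seed}(i). Suppose $a\ne a'$. We will show that the orbits of both $a$ and $a'$ are seeded, so from now on their roles are symmetric. By \eqref{shrink} and Lemma \ref{seed}(ii), we have:
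\begin{equation}\label{crit}
\parbox{0.8\textwidth}{if some $h\in G$ moves one of the ends $a,a'$ and is trivial near the other, then the orbit of the other is seeded.}
\end{equation}

To find such an $h$, we use the fact that one of the two parts of $\Supp(y_N)$ is much larger than the other. Let $\eta>0$ be the least measure of an orbit. Fix $m\ge n_0$ with $a(m)\ne a'(m)$. Take $N\geq m$ such that \eqref{shrink} holds and $2^{-N}<\eta$, and put $y=y_N$. The vertices $s_N$ and $s_N'$ are distinct and marked, so Lemma \ref{marked}(iii) applies.

Let $u$ be the lowest vertex at which $y$ flips, and let $n\geq N$ be its level. By symmetry we may assume $u\in T_{a(m)}$. Then $\partial T_u$ is contained in the orbit of $a$, and $y$ moves every end in $\partial T_u$.

Let $Z$ be the set of ends outside $\partial T_u$ near which $y$ is not trivial. An end that passes through no flip of $y$ is fixed by $y$. If such an end also has an unmarked vertex, then $y$ is trivial near it by \eqref{flip}. So, apart from finitely many ends, $Z$ is covered by the sets $\partial T_{u'}$, where $u'$ runs over the flips other than $u$. These flips lie on distinct levels greater than $n+N$. Hence
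$$\mu(Z)\le\sum_{j>n+N}2^{-j}=2^{-n-N}.$$
For Haar-random $g\in G$, the image of an end is distributed according to the normalized restriction of $\mu$ to its orbit. Therefore
$$\Pr(ga'\in Z)\le\frac{2^{-n-N}}{\eta}<2^{-n}\le\Pr(ga\in\partial T_u).$$
Choose $g$ with $ga\in\partial T_u$ and $ga'\notin Z$. Since $a(n)\ne a'(n)$, we also have $ga'\notin\partial T_u$. Thus $h=g^{-1}yg$ moves $a$ and is trivial near $a'$. By \eqref{crit}, the orbit of $a'$ is seeded.

It follows that for large $m'$ the group $R(a'(m'))$ contains an element that induces the nontrivial element of $W_2'$. This element moves all four vertices of depth $2$, so it moves $a'$. It is also trivial near $a$. Applying \eqref{crit} once more, we see that the orbit of $a$ is seeded. \qed

\subsection{Hausdorff dimensions}

For a closed subgroup $H\le\Aut(T_v)$ with image $H_n$ in $W_n$, put
$$\mathcal H(H)=\liminf_{n\to\infty}\frac{\log_2|H_n|}{\log_2|W_n|}.$$

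\begin{corollary}
For every vertex $v$, we have $\mathcal H(R(v))=1$.
\end{corollary}
\begin{proof}
Let $H=R(v)$, fix $J$, and let $n$ be large. Apply Theorem \ref{A} to each vertex $z$ of depth $n-J$ in $T_v$. It shows that the kernel of $H_n\to H_{n-1}$ contains every product of flips at depth $n-1$ that has an even number of flips above each such $z$. So $\log_2|H_n|-\log_2|H_{n-1}|\ge2^{n-1}-2^{n-J}$. This gives $\mathcal H(H)\ge1-2^{1-J}$ for every $J$.
\end{proof}

\section{From rigid stabilizers to types and subfields}

We call an algebraic extension of a number field \textbf{finitely ramified} if only finitely many primes ramify in it.

\subsection{Independence of types}

Let $K_m=K(V_m)$. For $w\in V_m$, let $L_w$ be the field generated over $K_m$ by the vertices of $T_w$. By Proposition \ref{window}(i), $L_w/K_m$ is not finitely ramified.

For $g\in\Gal(K_\infty/K_m)$, define the \textbf{type} of $g$ at $w$ to be
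$$\tau_w(g)=\big(\sgn_k(\rho_{w,k}(g))\big)_{k\ge1}\in\{\pm1\}^{\mathbb N}.$$
When $g$ is a Frobenius element, this string records which of the numbers $w-c_1,\ c_2-w,\ c_3-w,\dots$ are squares in the residue field. Up to a sign convention, it is the type of the factor $x-w$ in the sense of \cite{Settled}. Let $A_w$ be the image of the homomorphism $\tau_w$.

\begin{maintheorem}\label{B}
Let $m$ be sufficiently large, and let $X\subseteq V_m$ be a set in which no two vertices have the same grandparent.
\begin{itemize}
\item[(i)] For each $w\in X$, the intersection $E_w$ of $L_w$ with the compositum of the fields $L_{w'}$, $w'\in X\setminus\{w\}$, is finitely ramified over $K_m$.
\item[(ii)] The image of $(\tau_w)_{w\in X}$ has finite index in $\prod_{w\in X}A_w$.
\end{itemize}
\end{maintheorem}
\begin{proof}
Take $m$ so large that the conclusion of Theorem \ref{A} holds with $J=2$ for every vertex in $V_{m-2}$.

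(i) We show that every $m$-inertia element $y$ is trivial on $E_w$. By Corollary \ref{two}, $y$ fixes $V_m$ and is nontrivial above at most two of its vertices. The claim is clear unless these are $w$ and some $w'\in X\setminus\{w\}$.

In that case, the rigid stabilizer of the grandparent of $w'$ contains an element $h$ with $hw'=-w'$. This $h$ is trivial on $T_w$. So $hyh^{-1}$ fixes $V_m$, agrees with $y$ on $L_w$, and is supported in $T_w\cup T_{-w'}$. Since $-w'\notin X$, it is trivial on the compositum, and hence on $E_w$. As $E_w\subseteq L_w$, the element $y$ is trivial on $E_w$ too.

(ii) The index equals the number of continuous characters $(\chi_w)_{w\in X}$ of $\prod_w A_w$ with $\prod_w\chi_w\circ\tau_w=1$. For such a character, the field of degree at most $2$ over $K_m$ cut out by $\chi_w\circ\tau_w$ lies in $E_w$, and this field determines $\chi_w$. A number field has only finitely many quadratic extensions unramified outside a given finite set of primes, so (ii) follows from (i).
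\end{proof}

\subsection{Galois subfields}

\begin{maintheorem}\label{C}
In each of the following cases, $L$ is an abelian extension of a finitely ramified extension of $K$.
\begin{itemize}
\item[(i)] Every $f^n-\alpha$ is irreducible, and $L\subsetneq K_\infty$ is Galois over $K$.
\item[(ii)] $L=K(T_v)\cap K(v,\,T\setminus T_v)$ for some vertex $v$.
\end{itemize}
\end{maintheorem}
\begin{proof}
Put $F=K$ in case (i) and $F=K(v)$ in case (ii), so that $L/F$ is Galois. Let $H=\Gal(K_\infty/L)$. We first show that $H$ has no finite orbit on $\partial T$. By Theorem \ref{A}, for any vertex $z$, the $R(z)$-orbit of an end through $z$ has at least $2^{J-1}$ elements for every $J$. So it is infinite.

In case (ii), $H$ contains $R(z)$ for every $z$ on the level of $v$, and the claim follows. In case (i), some $h\in H$ moves some vertex $z$. For $r\in R(z)$, the element $[r,h]$ lies in $H$ and acts as $r$ on $T_z$. So $H$ has an infinite orbit. Since $H$ is normal and $G$ is transitive on $\partial T$, all orbits of $H$ are infinite.

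Now take $N$ as in Lemma \ref{displace}. Let $y,y'\in\Gal(K_\infty/F)$ be $N$-inertia elements. By Corollary \ref{two}, there is an $h\in H$ such that $hyh^{-1}$ and $y'$ have disjoint supports. So the images of $y$ and $y'$ in $\Gal(L/F)$ commute. All such images therefore generate an abelian closed subgroup of $\Gal(L/F)$. Its fixed field is unramified over $F$ at every prime above an $N$-good prime, so it is finitely ramified over $K$.
\end{proof}

\section{Rational parameters}

We now check that the hypothesis of eventual stability is always satisfied when $c\in\mathbb Q$. The case $\p\mid2$ of the next proposition is due to Jones and Levy \cite{JL}, and we include a short proof. The other case uses the familiar description of $x^2$ and $x^2-2$ in terms of the multiplicative group.

\begin{proposition}\label{ES}
Suppose $c$ is integral at a prime $\p$ of $K$, and either $\p\mid2$ or $\p\mid c(c+2)$. Then $(f,\alpha)$ is eventually stable.
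\end{proposition}
\begin{proof}
It is enough to show that every end $(\alpha_n)$ satisfies
\begin{equation}\label{deg}
[K(\alpha_n):K]\ge\delta2^n\quad\text{for some }\delta>0\text{ and all }n.
\end{equation}
Indeed, all but finitely many of the extensions $K(\alpha_{n+1})/K(\alpha_n)$ are then quadratic. So for some $m$, every $f^n-\alpha_m$ is irreducible over $K(\alpha_m)$, and the orbit of the end is open. By compactness there are finitely many orbits.

Let $\nu$ be a valuation of $\overline K$ above $\p$. Suppose there are nonzero $e_n\in K(\alpha_n)$ with $\nu(e_{n+1})=\nu(e_n)/2\ne0$ for all large $n$. Then the ramification indices give \eqref{deg}. If $\nu(\alpha)<0$, we can take $e_n=\alpha_n$. So assume $\nu(\alpha)\ge0$. For any $j\ge1$, the nonzero numbers $e_n=f^j(\alpha_n)-\alpha_n$ satisfy
\begin{equation}\label{e}
e_{n-1}=e_n(e_n+2\alpha_n).
\end{equation}

\emph{Case 1: $\p\mid2$.} Here $f$ permutes the residue field, so we can choose $j$ with $\nu(e_0)>0$. By \eqref{e}, the $\nu(e_n)$ are positive and decreasing. If $\nu(e_n)\ge\nu(2)$, then $\nu(e_{n-1})\ge\nu(e_n)+\nu(2)$, so this happens for only finitely many $n$. For all other $n$ we have $\nu(e_{n-1})=2\nu(e_n)$.

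\emph{Case 2: $\p$ is odd and $c\equiv\alpha\equiv0$.} All $\nu(\alpha_n)$ are positive. If $\nu(\alpha_m)<\nu(c)$ for some $m$, then $\nu(\alpha_n)$ is halved at every later step, and we are done. Otherwise take $j=1$. Then $\nu(e_n)\ge\nu(c)$, and \eqref{e} gives $\nu(e_{n-1})\ge\nu(e_n)+\nu(c)$ for all $n$. This is impossible.

\emph{Case 3: $\p$ is odd, and either $c\equiv0\not\equiv\alpha$ or $c\equiv-2$.} Let $\mathbb F_q$ be the residue field. We can write the residue of $\alpha_n$ as $t_n$ in the first situation and as $t_n+t_n^{-1}$ in the second, where $t_n\in\overline{\mathbb F}_q^{\times}$ and $t_{n+1}^2=t_n$. We use the same $t_0$ for all ends.

If some $t_m$ has even order, then $2^{n-m}$ divides the order of $t_n$ for $n\ge m$. The order of $q$ modulo $2^{i}$ is at least a constant times $2^{i}$, so the residue degrees give \eqref{deg}. Conjugate ends have the same degrees. Hence we may assume that, for every conjugate of our end, all $t_n$ have odd order.

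The $t_n$ are then determined by $t_0$, so all these conjugates have the same residues. The residues are nonzero, so $\alpha_n\not\equiv-\alpha_n$, and by induction on $n$ the conjugates coincide. Thus the $\alpha_n$ are infinitely many distinct elements of $K$ of bounded height, contradicting Northcott's theorem.
\end{proof}

\begin{corollary}
If $c\in\mathbb Q$, then $(f,\alpha)$ is eventually stable over every number field $K$ containing $\alpha$. Hence Theorems \ref{A}, \ref{B} and \ref{C} hold for it.
\end{corollary}
\begin{proof}
Write $c=a/b$ in lowest terms. If $b$ is odd, use a prime above $2$. If $b$ is even, then $a$ and $a+2b$ are odd integers that differ by at least $4$, so one of them has an odd prime factor $p$. This $p$ does not divide $b$, and we use a prime above it.
\end{proof}

\section{Final remarks}

The gap between Theorem \ref{A} and Jones's conjecture is the quotient $W_J/W_J'$. Our elements are commutators in $G_v$, so the method cannot reach it. What has to be excluded is an infinite supply of independent relations of the form $\prod_{k\in I}(c_k-v)=\square$ in $K(v)$, for a fixed vertex $v$. For $\alpha=0$ and about half of all rational $c$ outside a certain interval, Stoll \cite{Stoll26} excludes such relations by using quadratic characters. We do not know how to do so for a general base point.

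If $G$ has finite index, then the finitely ramified fields in Theorems \ref{B} and \ref{C} can be taken to be number fields. Proving this directly would be a natural intermediate step.

Finally, Boston and Jones \cite{BJ} conjectured that settled elements are dense in $G$; see \cite{EK} for recent progress in the PCF case. A stable cycle imposes a sign condition on every higher level, so relations of the above form also stand in the way of deducing that conjecture from Theorem \ref{A}. We do not prove it, nor the settledness conjecture of \cite{Settled} over finite fields.

\end{document}
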